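\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Linear relations between Galois conjugates]
{Local--Global Analysis of Linear Relations between Galois Conjugates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
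We determine which linear relations can hold between algebraic numbers that
are conjugate over a number field $K$. For a single relation this proves the
number field form of Smyth's conjecture, formulated by Hardt and Yin. The case
$K=\QQ$ is a theorem of Ellenberg and Hardt. The result follows from a
local--global principle: finitely many partial linear maps of a $K$-vector
space are induced by Galois automorphisms if and only if they preserve a norm
at every place. This principle also describes all possible systems of
relations. The proof turns an almost invariant Gaussian weight on a lattice
into an exactly invariant weight of finite support. As an application we
characterise the point sets with algebraic coordinates that are contained in
a finite transitive set.
\end{abstract}

\maketitle

\section{Introduction: Smyth's problem}

This paper is about the equation
\begin{equation}\label{e-rel}
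a_1\gamma_1+\dots+a_r\gamma_r=0 .
\end{equation}
The coefficients are given non-zero elements of a number field $K$. The
unknowns are non-zero algebraic numbers, which are required to be conjugate
over $K$. Not every such equation can be solved. For instance,
$\gamma_1+\gamma_2=3\gamma_3$ is impossible, since after applying a Galois
automorphism we may assume that $\gamma_3$ has the largest modulus among its
conjugates. The same argument shows that at no place of $K$ can one
coefficient dominate the others.

Smyth \cite{Smy86} found these necessary conditions for $K=\QQ$ and
conjectured in 1986 that they are sufficient. He also showed that the problem
is combinatorial. Equation \eqref{e-rel} is solvable exactly if
$\sum a_i\Pi_i$ is singular for some permutation matrices $\Pi_i$.
Equivalently, there is a finite list of non-zero solutions of $\sum a_ix_i=0$
in which every value occurs equally often in each of the $r$ positions.

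Hardt and Yin \cite{HY22} proved the analogue of the conjecture over
$\mathbb F_q(t)$. They also stated a conjecture for arbitrary number fields,
where the archimedean inequalities have to be taken strict. Smyth's original
conjecture was proved in 2025 by Ellenberg and Hardt \cite{EH25}. They
interpreted it as a Hasse principle for equations whose unknowns are random
variables. As far as we know, the conjecture for general number fields has
remained open, and no criterion was available for several simultaneous
relations, even over $\QQ$.

We settle both questions. They are special cases of a local--global principle
for partial linear maps, whose one-dimensional case is Kronecker's theorem on
roots of unity. In the language of \cite{EH25}, we prove the Hasse principle
for \emph{every} homogeneous linear system, provided that solutions are
required to span the ambient space. Without this proviso it is false.

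The principle has a geometric consequence. Leader, Russell and Walters
\cite{LRW12} studied subsets of finite transitive sets in connection with
Euclidean Ramsey theory. Such a set lies on a sphere, but the converse fails
for generic configurations \cite{LRW12,LRW11,Ebe13}. We give an exact
criterion for configurations with algebraic coordinates. In particular, the
converse is true if the coordinates are rational.

\medskip
The problem is related to the spectral theory of percolation Hamiltonians.
A null vector of $\sum a_i\Pi_i$ is a zero energy state of a hopping operator
on a finite graph. Veseli\'c \cite{Ves05} showed that on amenable graphs every
jump of the integrated density of states comes from finitely supported
eigenfunctions, because the boundary of a large region is negligible against
its volume. Following L\"uck \cite{Luc94} and Farber \cite{Far98}, he then
studied these energies through all embeddings of their number field at once.
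We go in the opposite direction, from arithmetic conditions
to a finitely supported state. All embeddings together turn the possible local
values of the state into a Euclidean lattice. A wide Gaussian weight on this
lattice, cut off outside a large ball, solves the problem up to an error which
is negligible against the weight in the bulk. The bulk then absorbs the error.

The plan of first building an approximate solution from local data and then
making it exact is that of \cite{EH25}. Estimating Gaussian lattice sums by
Poisson summation is standard, see \cite{Ban93}. The new step is the
correction. We move the error towards the origin, adding only non-negative
mass, until it lies in a fixed finite-dimensional space. The cost is
quasi-polynomial, whereas the initial error is exponentially small.

\medskip
Section \ref{s-results} states the results on conjugates and on transitive
sets, and Section \ref{s-general} states the general principle. In Section
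\ref{s-weights} we set up the corresponding problem on lattices, which is
solved in Section \ref{s-finite}. The arithmetic statements are deduced in
Section \ref{s-arith} and the geometric one in Section \ref{s-trans}.

\section{Results}\label{s-results}

Throughout, $K$ is a number field with algebraic closure $\overline K$.
\emph{Conjugate} means conjugate over $K$, and conjugates need not be
distinct. For a place $v$ we write $K_v$ for the completion and $|\cdot|_v$
for its absolute value, which is the usual one if $K_v=\RR$ or $\CC$.

\begin{thm}\label{t-smyth}
Let $r\ge2$ and $a_1,\dots,a_r\in K^\times$. Equation \eqref{e-rel} has a
solution in non-zero conjugates if and only if at least one of the following
holds.
\begin{enumerate}[\rm(a)]
\item For every $i$,
\[
|a_i|_v<\sum_{j\ne i}|a_j|_v \ \text{ at all archimedean } v,\qquad
|a_i|_v\le\max_{j\ne i}|a_j|_v \ \text{ at all finite } v .
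\]
\item There are roots of unity $\zeta_1,\dots,\zeta_r\in K$ with
$\sum a_i\zeta_i=0$.
\end{enumerate}
In case {\rm(a)} the $\gamma_i$ can be chosen so that every $K$-linear
relation between them is a multiple of \eqref{e-rel}. In particular they are
then distinct.
\end{thm}

The sufficiency of (a) is the conjecture of \cite{HY22}. For $K=\QQ$, equality
in an archimedean inequality implies (b), so we recover the theorem of
\cite{EH25}. In general weak inequalities do not suffice, as pointed out in
\cite{HY22}. An example is
\begin{equation}\label{e-example}
\gamma_1+\gamma_2=\lambda\gamma_3,\qquad
\lambda=\tfrac12(1+\sqrt{-15}),\qquad K=\QQ(\lambda).
\end{equation}
Here $\lambda$ is an algebraic integer of modulus $2$, and both (a) and (b)
fail.

\medskip
For several relations the inequalities are replaced by norms. If $V$ is a
finite-dimensional $K$-vector space, put $V_v=V\otimes_KK_v$. By a \emph{norm}
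on $V_v$ we always mean a Euclidean norm if $v$ is real, a Hermitian norm if
$v$ is complex, and an ultrametric norm if $v$ is finite.

\begin{thm}\label{t-systems}
Let $\cR\subset K^r$ be a subspace which contains no standard basis vector.
Let $u_1,\dots,u_r$ be the images of the standard basis in $V=K^r/\cR$. There
are conjugates $\gamma_1,\dots,\gamma_r$ with
\[
\Big\{a\in K^r \;\Big|\; \sum a_i\gamma_i=0\Big\}=\cR
\]
if and only if for every place $v$
\begin{equation}\label{e-local}
\text{there is a norm on $V_v$ with } \|u_1\|=\dots=\|u_r\| .
\end{equation}
\end{thm}

For $K=\QQ$ these conditions say that the $u_i$ lie on an ellipsoid centred at
the origin, and that each of them is primitive in the lattice they generate.
For example, any finite set of primitive integer vectors of equal length
satisfies exactly the same linear relations as some set of conjugate algebraic
numbers.

\medskip
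A finite subset of a Euclidean space is \emph{transitive} if its group of
isometries acts transitively on it. A set $X=\{x_1,\dots,x_r\}\subset\RR^n$ is
\emph{subtransitive} if it is congruent to a subset of a finite transitive set
in some dimension. The affine dependences of $X$ form the space
\[
\cR(X)=\Big\{a\in\RR^r\;\Big|\;\sum a_i=0,\ \sum a_ix_i=0\Big\}.
\]

\begin{thm}\label{t-trans}
Assume that $\cR(X)$ is spanned by $\cR=\cR(X)\cap K^r$ for a number field
$K\subset\RR$. Then $X$ is subtransitive if and only if it lies on a sphere
and \eqref{e-local} holds at all archimedean places of $K$. In particular,
every finite subset of a sphere with rational coordinates is subtransitive.
\end{thm}

\begin{rem}[Kites]
For $-1<a<1$ consider the four points $(\pm1,0)$, $(a,\pm\sqrt{1-a^2})$. By
\cite{LRW11} they are not subtransitive if $a$ is transcendental. Their affine
dependence has the coefficients $1+a,1-a,-1,-1$. Hence Theorem \ref{t-trans}
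and Lemma \ref{l-polygon} decide the remaining cases: for algebraic $a$ the
kite is subtransitive if and only if all real conjugates of $a$ over $\QQ$ lie
in $(-1,1)$. So it is subtransitive for $a=1/3$, but not for $a=\sqrt2-1$.
\end{rem}

\section{Generalisations: Partial linear maps and equations in distribution}
\label{s-general}

Theorem \ref{t-systems} asks for Galois automorphisms which carry the line
$Ku_1$ to the lines $Ku_i$ in a prescribed way. The lines may be replaced by
arbitrary subspaces, and we give the proof in this generality.

\begin{thm}\label{t-main}
Let $V$ be a finite-dimensional $K$-vector space, and let
$g_i\colon A_i\to B_i$, $1\le i\le k$, be linear isomorphisms between
subspaces of $V$. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item There are a $K$-linear injection $\iota\colon V\to\overline K$ and
$\sigma_i\in\Gal(\overline K/K)$ with $\iota(g_ia)=\sigma_i\iota(a)$ for all
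$i$ and $a\in A_i$.
\item There are a finite set $\Omega$, a $K$-linear injection
$\iota\colon V\to K^\Omega$ and permutations $\pi_i$ of $\Omega$ with
$\iota(g_ia)(\pi_i\omega)=\iota(a)(\omega)$ for all $i$, $a\in A_i$ and
$\omega\in\Omega$.
\item For every place $v$ there is a norm $\|\cdot\|_v$ on $V_v$ for which all
the maps $g_i\colon(A_i)_v\to(B_i)_v$ are isometric.
\end{enumerate}
Moreover, suppose that norms as in {\rm(iii)} and a real place $v$ are given.
Then one can arrange in {\rm(ii)} that a positive multiple of the quadratic
form $\sum_\omega\iota(\cdot)(\omega)^2$ on $V_v$ is arbitrarily close to
$\|\cdot\|_v^2$.
\end{thm}

For $V=K$ this says that an element of absolute value one at all places is a
root of unity. The implication (iii)$\Rightarrow$(ii) can be seen as a linear
counterpart of Hrushovski's theorem \cite{Hru92}, which extends the partial
isomorphisms of a finite graph to automorphisms of a larger finite graph.

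Now let $S_i,T_i\colon W\to W_i$ be finitely many pairs of linear maps between
finite-dimensional $K$-vector spaces. Consider the equations
\begin{equation}\label{e-distr}
S_i\xi \text{ and } T_i\xi \text{ have the same distribution, for every } i,
\end{equation}
where the unknown $\xi$ is a random vector. A solution over $K$ has finite
support in $W$, and a solution over $K_v$ has compact support in $W_v$. We
call a solution \emph{full} if its support spans $W$, respectively $W_v$.

\begin{cor}\label{c-hasse}
The system \eqref{e-distr} has a full solution over $K$ if and only if it has
a full solution over every $K_v$.
\end{cor}

One cannot replace ``full'' by ``non-zero''. With $\lambda$ as in
\eqref{e-example}, ask for identically distributed $\xi_1,\xi_2,\xi_3$ with
$\xi_1+\xi_2=\lambda\xi_3$. At a finite place take $\xi_1,\xi_3$ independent
and uniform on the local integers. At the complex place take $\xi_3$ uniform
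on the unit circle and $\xi_1=\xi_2$. A non-zero solution over $K$ could be
taken with rational probabilities. By (ii)$\Rightarrow$(i) it would then give
a solution of \eqref{e-example} in non-zero conjugates, and there is none.

\begin{rem}[Jumps of the integrated density of states]
Let $K\subset\RR$. Take a bipartite graph whose edges are coloured with
$1,\dots,r$ so that every vertex meets every colour once. Let $H$ have hopping
amplitude $a_i$ on the edges of colour $i$. Suppose that an amenable group
acts freely on the coloured graph with finite quotient, and that the
integrated density of states of $H$ jumps at $0$. By \cite[Prop.~5.2]{Ves05}
there is a finitely supported $f\neq0$ with $Hf=0$. We may take $f$ to be
$K$-valued and supported on one side of the graph. Choose a vertex adjacent to
the support uniformly at random, and let $\xi_i$ be the value of $f$ at its
neighbour of colour $i$. The $\xi_i$ are identically distributed and
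$\sum a_i\xi_i=0$. Hence (a) or (b) of Theorem \ref{t-smyth} holds.
Conversely, either condition yields a finite coloured multigraph with a zero
energy state.
\end{rem}

\section{Weights on lattices and their defects}\label{s-weights}

Here we formulate the statement about lattices on which Theorem \ref{t-main}
rests, and prepare its proof. The application needs only one lattice. The
induction forces us to allow several, and also translates of lattices.

A \emph{cell} $(E,\Lambda)$ is a Euclidean space $E$ with a $\QQ$-structure on
which the scalar product is rational, together with a coset $\Lambda$ of a
lattice $\Lambda^0$ of full rank. We require $\Lambda$ to consist of rational
points, and we allow $E=\{0\}$. Write $\vol\Lambda$ for the covolume of
$\Lambda^0$.

In this section and the next, every subspace $A$ is linear, rational, and
belongs to a specified cell. The complement $A^\perp$ and the orthogonal
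projection $P_A$ are taken within that cell. The set $\Lambda_A:=P_A\Lambda$
is a coset of a full lattice in $A$, and $\Lambda^0\cap A^\perp$ is a full
lattice in $A^\perp$. We have
\begin{equation}\label{e-vol}
\vol\Lambda=\vol\Lambda_A\cdot\vol(\Lambda^0\cap A^\perp).
\end{equation}

\begin{dfn}
A \emph{system of height at most $h$} consists of finitely many disjoint cells
and of bijective linear isometries $g_i\colon A_i\to B_i$, $1\le i\le k$,
between subspaces of dimension at most $h$, such that
$g_i\Lambda_{A_i}=\Lambda_{B_i}$. The subspaces $A_i$ and $B_i$ may belong to
different cells.
\end{dfn}

A \emph{weight} is a finitely supported real function $\mu$ on the disjoint
union of the sets $\Lambda$. Its marginal on a subspace $A$ of the cell
$(E,\Lambda)$ is
\[
\mu_A(z)=\sum_{x\in\Lambda,\ P_Ax=z}\mu(x),\qquad z\in\Lambda_A .
\]
We put
\[
\partial\mu(i,z)=\mu_{A_i}(g_i^{-1}z)-\mu_{B_i}(z),
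\qquad 1\le i\le k,\ z\in\Lambda_{B_i},
\]
and call $\mu$ \emph{balanced} if $\partial\mu=0$. A \emph{defect} is a
function of the form $\partial\mu$, where $\mu$ may take both signs. The
\emph{radius} of a weight, or of a defect, is the largest value of $|x|$,
respectively $|z|$, on its support. For weights and defects $\|\cdot\|$
denotes the $\ell^1$-norm. Thus $\|\partial\mu\|\le2k\|\mu\|$.

The truncated Gaussian weight $\varphi_N$ is given on each cell by
\[
\varphi_N(x)=\vol\Lambda\cdot N^{-\dim E/2}\exp(-\pi|x|^2/N)
\quad\text{if } |x|\le N,
\]
and by $\varphi_N(x)=0$ otherwise.

\begin{prp}\label{p-main}
For every system of height at most $h$ there are $C,c>0$ with the following
properties.
\begin{enumerate}[\rm(i)]
\item Let $R\ge3$. Every defect $e$ of radius at most $R$ equals $\partial m$
for a \emph{non-negative} weight $m$ of radius at most $CR$ with
$\|m\|\le\exp(C(\log R)^h)\,\|e\|$.
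\item For all large $N$ there is a non-negative balanced weight $\mu_N$ of
radius at most $2N$ with $\|\mu_N-\varphi_N\|\le\exp(-cN)$.
\end{enumerate}
\end{prp}

Part (ii) is what we shall apply, and part (i) carries the induction on $h$.
In the following lemmas the system is fixed and constants may depend on it.

\begin{lem}\label{l-gauss}
There is $c_0>0$ such that $\|\partial\varphi_N\|=O(\exp(-c_0N))$.
\end{lem}

\begin{proof}
Let $\Gamma$ be a coset of a fixed full lattice in an $n$-dimensional
Euclidean space. Poisson summation gives, uniformly in the coset,
\[
\vol\Gamma\cdot N^{-n/2}\sum_{w\in\Gamma}\exp(-\pi|w|^2/N)=1+O(\exp(-c_0N)).
\]
Apply this to the cosets of $\Lambda^0\cap A^\perp$ and use \eqref{e-vol}.
Without the truncation, the marginal of the Gaussian on $A$ is
\[
\vol\Lambda_A\cdot N^{-\dim A/2}\exp(-\pi|z|^2/N)\,
\big(1+O(\exp(-c_0N))\big),
\]
uniformly in $z\in\Lambda_A$. The main term has bounded total mass, and $g_i$
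carries the main term for $A_i$ to the one for $B_i$. Finally, the truncation
removes a mass $O(\exp(-N))$.
\end{proof}

If $D\subset A_i$, then $g_iP_D=P_{g_iD}\,g_i$ on $A_i$. Therefore
\begin{equation}\label{e-sub}
g_i\Lambda_D=\Lambda_{g_iD}.
\end{equation}
A \emph{transport} of a subspace $D$ is the restriction to $D$ of a
composition of maps $g_i^{\pm1}$ which is defined on all of $D$. The identity
counts as a transport.

\begin{lem}\label{l-family}
Every subspace has only finitely many transports. There is a finite family
$\cA$ of subspaces of dimension at most $h$ which contains all $A_i$ and
$B_i$, and which is closed under transports and under intersections within a
cell. Furthermore, there is $\kappa\in(0,1)$ such that
\begin{equation}\label{e-angle}
|P_Ay|^2\le\kappa|y|^2+(1-\kappa)|P_{A\cap D}\,y|^2
\end{equation}
whenever $A,D\in\cA$ belong to the same cell and $y\in D$.
\end{lem}

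\begin{proof}
In each cell let $M$ be the lattice dual to $\Lambda^0$. Then $M\cap D$ is the
dual of $P_D\Lambda^0$ in $D$. By \eqref{e-sub}, a transport sends a basis of
$M\cap D$ to vectors of the same lengths in one of the lattices $M$. This
leaves finitely many possibilities.

We define the $j$-dimensional members of $\cA$ for $j=h,h-1,\dots,0$ in turn.
Take the $j$-dimensional subspaces which occur among the $A_i$ and $B_i$, or
as the intersection of two members of higher dimension. Add all their images
under transports. The resulting family is finite and has the stated
properties.

For \eqref{e-angle} write $y=y_0+y_1$ with $y_0=P_{A\cap D}\,y$. Then
$P_Ay=y_0+P_Ay_1$ is an orthogonal sum. The vector $y_1$ lies in the
orthogonal complement of $A\cap D$ in $D$, which meets $A$ only in $0$. By
compactness, $|P_Ay_1|^2\le\kappa|y_1|^2$ with some $\kappa<1$, and there are
only finitely many pairs $A,D$.
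\end{proof}

We now construct the systems of smaller height used in the induction. Consider
pairs $t=(D_t,y_t)$ with $D_t\in\cA$, $\dim D_t\ge1$ and
$y_t\in\Lambda_{D_t}$. If $D_t\subset A_i$, put $g_it=(g_iD_t,g_iy_t)$. Let
$O$ be an orbit of pairs under these partial maps and their inverses. The
\emph{fibre system} of $O$ has one cell for each $t\in O$, namely
\[
(D_t^\perp,\Lambda^t),\qquad
\Lambda^t=\{w\in D_t^\perp\mid y_t+w\in\Lambda\}.
\]
It has one isometry for each $(i,s)$ with $s\in O$ and $D_s\subset B_i$.
With $t=g_i^{-1}s$, this isometry is the restriction
\[
g_i\colon A_i\cap D_t^\perp\to B_i\cap D_s^\perp ,
\]
regarded as a map from a subspace of the cell $t$ to a subspace of the cell
$s$. For a defect $e$ of the original system we set
\[
e^O((i,s),w)=e(i,y_s+w).
\]

\begin{lem}\label{l-fibre}
The fibre system of $O$ is a system of height at most $h-1$, and $e^O$ is one
of its defects. Up to renaming the cells, there are only finitely many fibre
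systems.
\end{lem}

\begin{proof}
The set $\Lambda^t$ is a coset of $\Lambda^0\cap D_t^\perp$. The projection of
$\Lambda^s$ to $B_i\cap D_s^\perp$ consists of those $w$ in this subspace for
which $y_s+w\in\Lambda_{B_i}$. The same description holds for $t$ and $A_i$,
so $g_i$ maps one projection onto the other. The height drops because
$\dim D_t\ge1$.

If $e=\partial\mu$, define $\mu^O$ on the cell $t$ by $\mu^O(w)=\mu(y_t+w)$.
Its marginal on $B_i\cap D_s^\perp$ is $w\mapsto\mu_{B_i}(y_s+w)$, and
similarly for $A_i$. Hence $e^O=\partial\mu^O$.

By Lemma \ref{l-family} the size of $O$ is bounded. The fibre system is
determined by the partial maps $t\mapsto g_it$ on $O$, the subspaces
$D_t\in\cA$, and the cosets $\Lambda^t$. For given $D_t$ there are finitely
many such cosets, since they lie in $P_{D_t^\perp}\Lambda$ and
$\Lambda^0\cap D_t^\perp$ has finite index in $P_{D_t^\perp}\Lambda^0$.
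\end{proof}

\section{Finitely supported balanced weights}\label{s-finite}

This section contains the proof of Proposition \ref{p-main}, by induction on
$h$. The main step shrinks the radius of a defect by a fixed factor.

\begin{lem}\label{l-shrink}
Let $h\ge1$ and assume Proposition \ref{p-main} for height at most $h-1$. For
every system of height at most $h$ there are $\rho<1$, $R_0\ge3$ and $C$ with
the following property. If $R\ge R_0$ and $e$ is a defect of radius at most
$R$, then there is a weight $m\ge0$ of radius at most $2R$ such that
$e-\partial m$ has radius at most $\rho R$ and
\[
\|m\|\le\exp(C(\log R)^{h-1})\,\|e\| .
\]
\end{lem}

\begin{proof}
By Lemma \ref{l-fibre} there is a constant $C_1\ge1$ for which Proposition
\ref{p-main}(i) holds in all fibre systems. Put $\rho_0=0$. For $j=1,\dots,h$
let
\[
\theta_j=\big(\kappa+(1-\kappa)\rho_{j-1}^2\big)^{1/2}\in[\rho_{j-1},1),
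\]
and choose $\delta_j>0$ so small that
\begin{equation}\label{e-delta}
\theta_j+C_1\delta_j\le\rho_j:=(1-\delta_j^2)^{1/2}.
\end{equation}
Set $\rho=\rho_h$ and $R_0=\max_j3/\delta_j$.

We say that a defect has \emph{property $(j)$} if its radius is at most $R$
and if
\[
|P_Dz|\le\rho_jR
\]
for all $(i,z)$ in its support and all $D\in\cA$ with $D\subset B_i$ and
$\dim D\le j$. The given defect has property $(0)$. A defect with property
$(h)$ has radius at most $\rho R$, as we see by taking $D=B_i$.

It therefore suffices to prove the following claim and to apply it $h$ times.
\emph{If $e$ has property $(j-1)$, there is a weight $m\ge0$ of radius at most
$2R$, with $\|m\|\le\exp(C_1(\log R)^{h-1})\|e\|$, such that $e-\partial m$
has property $(j)$.}

\smallskip
Call a pair $t=(D_t,y_t)$ \emph{critical} if $\dim D_t=j$,
\[
\rho_jR<|y_t|\le R,\qquad\text{and}\qquad
|P_Dy_t|\le\rho_{j-1}R\ \text{ for all } D\in\cA,\ D\subsetneq D_t .
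\]
There are finitely many critical pairs. They form a union of orbits, because
$\cA$ is closed under transports. Let $t$ be critical, and let $A\in\cA$
belong to the same cell as $D_t$. By \eqref{e-angle},
\begin{equation}\label{e-side}
|P_Ay_t|\le\theta_jR\qquad\text{if } D_t\not\subset A .
\end{equation}

Let $z\in\Lambda_{B_i}$ and $|z|\le R$. We say that a critical pair $s$
\emph{covers} $(i,z)$ if $D_s\subset B_i$ and $P_{D_s}z=y_s$. In this case
\begin{equation}\label{e-near}
|z-y_s|^2=|z|^2-|y_s|^2\le\delta_j^2R^2 .
\end{equation}
At most one critical pair covers $(i,z)$. Indeed, a second one $s'$ would have
$D_{s'}\ne D_s$, and hence $D_s\not\subset D_{s'}$. Then \eqref{e-side},
\eqref{e-near} and \eqref{e-delta} would give the contradiction
\[
|y_{s'}|\le|P_{D_{s'}}y_s|+|z-y_s|\le(\theta_j+\delta_j)R\le\rho_jR .
\]
It follows that $\sum_O\|e^O\|\le\|e\|$, where $O$ runs through the critical
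orbits.

By \eqref{e-near} each of these defects $e^O$ has radius at most $\delta_jR$,
and $\delta_jR\ge3$. The induction hypothesis provides a weight $m^O\ge0$ of
the fibre system, of radius at most $C_1\delta_jR$, with
\[
\partial m^O=e^O,\qquad \|m^O\|\le\exp(C_1(\log R)^{h-1})\,\|e^O\| .
\]
For $t\in O$ move the part of $m^O$ in the cell $t$ back to the original
system by $w\mapsto y_t+w$, and call the result $m^t$. Let $m$ be the sum of
the $m^t$ over all critical $t$. This weight is non-negative and has the
required norm. Its radius is at most $R+C_1\delta_jR\le2R$.

It remains to examine
\[
\partial m(i,z)=\sum_t m^t_{A_i}(g_i^{-1}z)-\sum_s m^s_{B_i}(z).
\]
The terms with $D_t\subset A_i$ and those with $D_s\subset B_i$ are matched by
$s=g_it$. Since $\partial m^O=e^O$, a matched pair of terms contributes
$e(i,z)$ if $P_{D_s}z=y_s$, and $0$ otherwise. Together these terms give the
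restriction of $e$ to the covered points.

Every other non-zero term comes from a marginal $m^t_A$, where $A$ belongs to
the cell of $D_t$ but does not contain $D_t$. By \eqref{e-side} and
\eqref{e-delta} such a term is supported in
\[
|z|\le|P_Ay_t|+C_1\delta_jR\le\rho_jR .
\]

Thus a point $(i,z)$ in the support of $e-\partial m$ either satisfies
$|z|\le\rho_jR$, or is an uncovered point of the support of $e$. In the first
case there is nothing to check. In the second case, suppose that
$|P_Dz|>\rho_jR$ for some $D\in\cA$ with $D\subset B_i$ and $\dim D\le j$.
Property $(j-1)$ shows that $\dim D=j$ and that $(D,P_Dz)$ is critical. This
pair covers $(i,z)$, which is a contradiction. So $e-\partial m$ has property
$(j)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-main}]
We first note that there are $R_0$ and $C_2$ with the following property.
\begin{itemize}
\item[$(*)$] For every $R\ge3$ and every defect $e$ of radius at most $R$
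there is a weight $m\ge0$ of radius at most $2R$ such that $e'=e-\partial m$
has radius at most $R_0$, and
$\|m\|+\|e'\|\le\exp(C_2(\log R)^h)\,\|e\|$.
\end{itemize}
If $h=0$, all defects have radius zero and we take $m=0$. If $h\ge1$, we apply
Lemma \ref{l-shrink} with the radii $R,\rho R,\rho^2R,\dots$ as long as they
are at least $R_0$. There are $O(\log R)$ steps, and each multiplies the norm
of the defect by at most $1+2k\exp(C(\log R)^{h-1})$. This gives $(*)$.

The defects of radius at most $R_0$ form a finite-dimensional vector space
$U$. By the definition of a defect, there is a linear map $J$ from $U$ to the
space of weights with $\partial Je'=e'$. All weights $Je'$ are supported in
one finite set $F$, and $\|Je'\|\le C_3\|e'\|$.

To prove (ii), apply $(*)$ with $R=N$ and $e=-\partial\varphi_N$, and set
\[
\mu_N=\varphi_N+m+Je' .
\]
Then $\partial\mu_N=-e+\partial m+e'=0$. By Lemma \ref{l-gauss}, for large $N$,
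\[
\|m\|+\|Je'\|=O\big(\exp(C_2(\log N)^h-c_0N)\big)\le\exp(-c_0N/2).
\]
Outside $F$ we have $\mu_N=\varphi_N+m\ge0$. On the fixed set $F$ the weight
$\varphi_N$ is bounded below by a negative power of $N$. Hence for large $N$
the weight $\mu_N$ is strictly positive on $F$, and its radius is at most
$2N$. This proves (ii).

For (i), fix one of the weights $\mu_N$ and scale it to a balanced weight
$\mu_*\ge0$ with $\mu_*\ge C_3$ on $F$. Given $e$, take $m$ and $e'$ from
$(*)$. The weight
\[
m+Je'+\|e'\|\,\mu_*
\]
is non-negative, has defect $e$, and satisfies the required bounds.
\end{proof}

\section{From local norms to Galois conjugates}\label{s-arith}

We now prove Theorem \ref{t-main} and deduce Corollary \ref{c-hasse} and
Theorems \ref{t-systems} and \ref{t-smyth}. Besides the normal basis theorem
we use two classical facts. First, every symmetric group is a Galois group
over $K$ \cite{Ser92}. Second, an $\cO_K$-lattice in $V$ is determined by its
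completions at the finite places, and finitely many of these completions may
be replaced by arbitrary local lattices \cite[\S81]{OMe63}.

\begin{proof}[Proof of Theorem \ref{t-main}]
(i)$\Rightarrow$(ii). Choose a finite Galois extension $L/K$ containing
$\iota(V)$. A normal basis identifies $L$ with $K^\Omega$, where
$\Omega=\Gal(L/K)$, and the Galois group permutes the coordinates.

(ii)$\Rightarrow$(i). Choose $L/K$ whose Galois group is the symmetric group
of $\Omega$. As a representation of this group, $L$ is the regular one. So it
contains the permutation representation $K^\Omega$.

(ii)$\Rightarrow$(iii). Pull back the $\ell^2$-norm of $K_v^\Omega$ if $v$ is
archimedean, and the maximum norm if $v$ is finite.

(iii)$\Rightarrow$(ii). We construct a system with one cell. Let $M$ be an
$\cO_K$-lattice of full rank in $V$. The lattices $g_i(M\cap A_i)$ and
$M\cap B_i$ have the same completion at all but finitely many finite places.
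At each exceptional place replace $M_v$ by the unit ball of $\|\cdot\|_v$.
Since $(M\cap A)_v=M_v\cap A_v$ for every subspace $A$, the new lattice
satisfies
\begin{equation}\label{e-M}
g_i(M\cap A_i)=M\cap B_i\qquad\text{for all } i .
\end{equation}

Let $E=V\otimes_\QQ\RR=\bigoplus_{v\mid\infty}V_v$, with $\QQ$-structure $V$.
The form $\sum_{v\mid\infty}\|\cdot\|_v^2$ is positive definite, and it is
preserved by the real linear extensions of the $g_i$. Being preserved by these
maps is a rational linear condition on a quadratic form. Hence there are
rational positive definite forms, arbitrarily close to the given one, which
are also preserved. We use one of them as the scalar product of $E$.

Let $\Lambda$ be the lattice dual to $M$. The projection of $\Lambda$ to
$A_i\otimes_\QQ\RR$ is the dual of $M\cap A_i$, and likewise for $B_i$. By
\eqref{e-M} the isometry $g_i$ maps the first projection onto the second. So
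we have a system.

Let $\mu_N$ be the weight from Proposition \ref{p-main}(ii). Convergence of
Riemann sums for $\varphi_N$, and the bounds on the radius of $\mu_N$ and on
$\|\mu_N-\varphi_N\|$, show that
\begin{equation}\label{e-moment}
\frac{2\pi}{N}\sum_x\mu_N(x)\la a,x\ra^2\longrightarrow|a|^2
\qquad (a\in E,\ N\to\infty).
\end{equation}
Fix a large $N$. The non-negative balanced weights which vanish outside the
support of $\mu_N$ form a rational polyhedral cone. We may therefore
approximate $\mu_N$ by a rational weight in this cone. Clearing denominators
gives a balanced weight $\mu$ with non-negative integer values.

Let $(x_\omega)_{\omega\in\Omega}$ be a list which contains each $x$ exactly
$\mu(x)$ times. Since $\mu$ is balanced, there are permutations $\pi_i$ with
$g_iP_{A_i}x_\omega=P_{B_i}x_{\pi_i\omega}$. Consequently
\[
\la g_ia,x_{\pi_i\omega}\ra=\la a,x_\omega\ra\qquad(a\in A_i).
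\]
Every $\QQ$-linear form on a finite-dimensional $K$-vector space equals
$\Tr_{K/\QQ}\circ\,\ell$ for a unique $K$-linear form $\ell$. Let
$\ell_\omega\colon V\to K$ correspond to $\la\cdot,x_\omega\ra$. Uniqueness,
applied on $A_i$, gives $\ell_{\pi_i\omega}(g_ia)=\ell_\omega(a)$. So
$\iota(a)(\omega)=\ell_\omega(a)$ satisfies the identity in (ii).

By \eqref{e-moment}, a positive multiple of $\sum_\omega\la a,x_\omega\ra^2$
is as close as we wish to $|a|^2$. In particular this form is positive
definite, so $\iota$ is injective. If $v$ is real and $a\in V_v\subset E$,
then $\la a,x_\omega\ra$ is the value at $a$ of the $K_v$-linear extension of
$\ell_\omega$. This proves the last assertion of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-hasse}]
A full solution over $K$ is a full solution over every $K_v$. Conversely,
assume that full local solutions exist. Then $S_i$ and $T_i$ have the same
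image, so we may assume that both are surjective. On $V=W^*$ define partial
isomorphisms by $g_i(\eta\circ S_i)=\eta\circ T_i$ for $\eta\in W_i^*$.

Let $\xi$ be a full solution over $K_v$. For $\ell\in V_v$ let $\|\ell\|_v$ be
the $L^2$-norm of $\ell(\xi)$ if $v$ is archimedean, and its $L^\infty$-norm
if $v$ is finite. This is a norm because $\xi$ is full, and the $g_i$ preserve
it by \eqref{e-distr}. Take $\iota$ from Theorem \ref{t-main}(ii), and define
$\xi_\omega\in W$ by $\ell(\xi_\omega)=\iota(\ell)(\omega)$. The $\xi_\omega$
span $W$, and $T_i\xi_{\pi_i\omega}=S_i\xi_\omega$. A uniformly random
$\omega$ gives a full solution over $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-systems}]
Apply Theorem \ref{t-main} to the maps $g_i\colon Ku_1\to Ku_i$ with
$g_iu_1=u_i$. The injections $\iota$ in (i) correspond, through
$\gamma_i=\iota(u_i)$, to the tuples of conjugates with relation space $\cR$.
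\end{proof}

For a single relation the local conditions can be made explicit.

\begin{lem}\label{l-polygon}
Let $r\ge3$, and let $\cR$ be spanned by one vector $a\in(K^\times)^r$. Then
\eqref{e-local} holds at a place $v$ if and only if the inequalities of
Theorem \ref{t-smyth}{\rm(a)} hold at $v$.
\end{lem}

\begin{proof}
Since $\sum a_iu_i=0$, condition \eqref{e-local} implies the weak
inequalities. Equality at an archimedean place would make all $u_i$
proportional, whereas $\dim V=r-1\ge2$.

For the converse let $v$ be finite, and give $V_v$ the quotient of the maximum
norm of $K_v^r$. Then $\|u_i\|\le1$. If $\|u_i\|<1$, there is $t\in K_v$ with
$|1-ta_i|_v<1$ and $|ta_j|_v<1$ for all $j\ne i$. This gives
$|a_i|_v>\max_{j\ne i}|a_j|_v$, which is excluded.

Now let $v$ be archimedean and $b_i=|a_i|_v$. It suffices to find unit vectors
$w_1,\dots,w_r$ which span $\RR^{r-1}$ and satisfy $\sum b_iw_i=0$. Indeed,
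$u_i\mapsto(b_i/a_i)w_i$ then defines an isomorphism $V_v\to K_v^{r-1}$, and
we pull back the standard norm. For $r=3$ take a non-degenerate triangle with
sides $b_i$. For $r>3$ order the numbers so that $b_1\ge\dots\ge b_r$, and
choose $b$ slightly smaller than $b_{r-1}+b_r$. Both $(b_1,\dots,b_{r-2},b)$
and $(b_{r-1},b_r,b)$ satisfy the strict inequalities. By induction the first
tuple gives a closed polygon whose sides span $\RR^{r-2}$. Replace its side of
length $b$ by the other two sides of a triangle which extends into a new
dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-smyth}]
Condition (a) forces $r\ge3$. Its sufficiency and the last assertion follow
from Lemma \ref{l-polygon} and Theorem \ref{t-systems}. If (b) holds, apply
Theorem \ref{t-main} to $V=K$, with $g_i$ the multiplication by $\zeta_i$. We
obtain $\gamma\ne0$ such that all $\zeta_i\gamma$ are conjugate to $\gamma$.

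Conversely, let non-zero conjugates satisfy \eqref{e-rel}, and let $V$ be
their $K$-linear span. By Theorem \ref{t-main}, every $V_v$ has a norm for
which the $\gamma_i$ have equal length. This gives the weak form of all
inequalities in (a). If one of the archimedean inequalities is an equality,
then the $\gamma_i$ are proportional in $V_v$, so $\dim V=1$. Thus
$\gamma_i=\zeta_i\gamma_1$ with $\zeta_i\in K$. Each $\zeta_i$ has absolute
value one at every place and is therefore a root of unity. So (b) holds.
\end{proof}

\section{Subsets of transitive sets}\label{s-trans}

It remains to prove Theorem \ref{t-trans}. Let $V=K^r/\cR$, and let
$g_i\colon Ku_1\to Ku_i$ be given by $g_iu_1=u_i$. Let $v_0$ be the place
defined by $K\subset\RR$, so that $V_{v_0}=\RR^r/\cR(X)$. For any choice of
the origin, $u_i\mapsto(x_i,1)$ defines an injective linear map on $V_{v_0}$.

\smallskip
Suppose that $X$ is contained in a finite transitive set $Y$. Put the origin
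at the centroid of $Y$ and restrict to the span of $Y$. Then the symmetry
group $G$ of $Y$ is a finite orthogonal group, and $X$ lies on a sphere. Let
$G$ act trivially on the additional coordinate, and choose $h_i\in G$ with
$h_i(x_1,1)=(x_i,1)$.

Every finite-dimensional real representation of $G$ embeds in a permutation
representation $\RR^\Omega$. Hence there is an injective linear map
$\iota\colon V_{v_0}\to\RR^\Omega$ with $\iota(u_i)=h_i\iota(u_1)$. In a
$K$-basis of $V$ these are linear equations over $K$ for the matrix of
$\iota$. Their solutions over $K$ are dense among the real ones, and
injectivity is an open condition. So Theorem \ref{t-main}(ii) holds, and
\eqref{e-local} follows at all places.

\smallskip
Conversely, suppose that $X$ lies on a sphere centred at the origin and that
\eqref{e-local} holds at the archimedean places. At a finite place $v$ it
holds automatically. Indeed, there is a linear form $s$ on $V$ with $s(u_i)=1$
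for all $i$. Choose a norm $\|\cdot\|'$ on $(\ker s)_v$ with
$\|u_i-u_1\|'\le1$ for all $i$, and use the norm
\[
\|a\|=\max\big(|s(a)|_v,\ \|a-s(a)u_1\|'\big).
\]

Let $\cS$ be the real vector space of quadratic forms $q$ on $V_{v_0}$ with
$q(u_1)=\dots=q(u_r)$. Let $\cT\subset\cS$ consist of the forms
$|\iota(\cdot)|^2$, where $\iota$ is a linear map to a Euclidean space which
sends all $u_i$ into one orbit of a finite orthogonal group. Rescaling and
taking direct sums show that $\cT$ is a convex cone.

Every positive definite $q\in\cS$ can serve as the squared norm at $v_0$ in
Theorem \ref{t-main}(iii). By the last assertion of that theorem, $q$ lies in
the closure of $\cT$. The positive definite forms are an open subset of $\cS$,
and a convex set in finite dimension contains the interior of its closure.
Thus $\cT$ contains all positive definite forms in $\cS$.

In particular, $\cT$ contains the form pulled back by $u_i\mapsto(x_i,1)$. For
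the corresponding map $\iota$ we have $|\iota(u_i)-\iota(u_j)|=|x_i-x_j|$, and
the points $\iota(u_i)$ lie in a finite transitive set. This proves Theorem
\ref{t-trans}. If $K=\QQ$, then $v_0$ is the only archimedean place, and the
same form shows that \eqref{e-local} holds there. \qed

\begin{thebibliography}{LRW12}

\bibitem[Ban93]{Ban93}
W.~Banaszczyk.
New bounds in some transference theorems in the geometry of numbers.
\emph{Math. Ann.}, 296:625--635, 1993.

\bibitem[Ebe13]{Ebe13}
S.~Eberhard.
Almost all sets of $d+2$ points on the $(d-1)$-sphere are not subtransitive.
\emph{Mathematika}, 59:267--268, 2013.

\bibitem[EH25]{EH25}
J.~S. Ellenberg and W.~Hardt.
Smyth's conjecture and a non-deterministic Hasse principle.
arXiv preprint, 2025.

\bibitem[Far98]{Far98}
M.~Farber.
Geometry of growth: approximation theorems for $L^2$ invariants.
\emph{Math. Ann.}, 311:335--375, 1998.

\bibitem[Hru92]{Hru92}
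E.~Hrushovski.
Extending partial isomorphisms of graphs.
\emph{Combinatorica}, 12:411--416, 1992.

\bibitem[HY22]{HY22}
W.~Hardt and J.~Yin.
Linear relations among Galois conjugates over $\mathbb F_q(t)$.
\emph{Res. Number Theory}, 8, 2022.

\bibitem[LRW11]{LRW11}
I.~Leader, P.~A. Russell, and M.~Walters.
Transitive sets and cyclic quadrilaterals.
\emph{J. Comb.}, 2:457--462, 2011.

\bibitem[LRW12]{LRW12}
I.~Leader, P.~A. Russell, and M.~Walters.
Transitive sets in Euclidean Ramsey theory.
\emph{J. Combin. Theory Ser. A}, 119:382--396, 2012.

\bibitem[L\"uc94]{Luc94}
W.~L\"uck.
Approximating $L^2$-invariants by their finite-dimensional analogues.
\emph{Geom. Funct. Anal.}, 4:455--481, 1994.

\bibitem[OMe63]{OMe63}
O.~T. O'Meara.
\emph{Introduction to Quadratic Forms}.
Springer, Berlin, 1963.

\bibitem[Ser92]{Ser92}
J.-P. Serre.
\emph{Topics in Galois Theory}.
Jones and Bartlett, Boston, 1992.

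\bibitem[Smy86]{Smy86}
C.~J. Smyth.
Additive and multiplicative relations connecting conjugate algebraic numbers.
\emph{J. Number Theory}, 23:243--254, 1986.

\bibitem[Ves05]{Ves05}
I.~Veseli\'c.
Spectral analysis of percolation Hamiltonians.
\emph{Math. Ann.}, 331:841--865, 2005.
Numbering as in arXiv:math-ph/0405006.

\end{thebibliography}

\end{document}
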